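\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{A power saving for triangle-free arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By the Szemer\'edi--Trotter theorem, $n$ points and $n$ lines in the real
plane have $O(n^{4/3})$ incidences. Solymosi proved that the number is
$o(n^{4/3})$ if no $k$ of the points in general position are pairwise joined
by lines of the arrangement. It has been conjectured that the exponent itself
drops. We prove this for $k=3$: there is an absolute $\varepsilon>0$ such that
every triangle-free arrangement has $O(n^{4/3-\varepsilon})$ incidences.
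Nothing is assumed about the coordinates, and the bound holds for every
subgraph of an incidence graph that has no cycle of length six.
\end{abstract}

\section{Introduction}

Szemer\'edi and Trotter \cite{ST} proved that $m$ points and $n$ lines in the
real plane have
\begin{equation}\label{st}
O\big((mn)^{2/3}+m+n\big)
\end{equation}
incidences. Equivalently, for $k\ge2$ there are $O(m^2/k^3+m/k)$ lines
containing at least $k$ of the points. Grids attain the bound, and one expects
arrangements that come near it to share some features of grids. Solymosi
\cite{So} showed that $n$ points and $n$ lines with $cn^{4/3}$ incidences
contain, for large $n$, a set of $k$ points in general position that are
pairwise joined by lines of the arrangement. His proof rests on graph removal,
and with Fox's bound \cite{Fox} it saves a factor exponential in $\log^*n$.

Whether a power of $n$ can be saved is a question mentioned by Brass, Moser and
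Pach \cite[p.~291]{BMP}. Mirzaei and Suk \cite{MS} conjectured such a saving
for every forbidden configuration and proved it for grids. Balko and Frankl
\cite{BF} refuted the general conjecture and obtained a saving for subdivided
cliques, leaving Solymosi's configurations open. Solymosi and Tidor \cite{SoT}
have recently reported a structure theorem for arrangements within a constant
factor of \eqref{st}.

\medskip

Here we prove the conjecture for triangles. A \emph{triangle} consists of three
non-collinear points of the arrangement and three of its lines that join them
in pairs.

\begin{theorem}\label{main}
There are absolute constants $\varepsilon>0$ and $n_0$ such that every
arrangement of $n\ge n_0$ points and $n$ lines in the real plane with at least
$n^{4/3-\varepsilon}$ incidences contains a triangle. Moreover, every set of at
least $n^{4/3-\varepsilon}$ of its incidences contains the six incidences of a
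triangle.
\end{theorem}

\begin{corollary}\label{cor}
If $\sqrt m\le n\le m^2$, a triangle-free arrangement of $m$ points and $n$
lines has $O\big((mn)^{2/3}\min(m^2/n,n^2/m)^{-\varepsilon}\big)$ incidences.
\end{corollary}

We do not compute $\varepsilon$, and we do not obtain a power saving for
$k\ge4$.

\medskip

Solymosi finds his triangle inside one cell of a partition of the plane. The
statement he uses there implies Roth's theorem, so by Behrend's example
\cite{Be} it has no polynomial bound. We construct many overlapping families of
cells and find a triangle with two sides in different cells. In an integer grid
our cells would be the residue classes modulo large primes. In general they are
small balls at the places of a number field.

Heights and the product formula were used to beat the exponent $4/3$ for unit
distances by OpenAI \cite{OA}; see also Solymosi \cite{So2}. We also borrow from
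Gallagher's larger sieve \cite{Ga}, from the determinant method of Bombieri and
Pila \cite{BP} as used by Helfgott and Venkatesh \cite{HV}, from Forster's
rescaling \cite{Fo}, and from the low-rank approximations of Frieze and Kannan
\cite{FK}.

\section{Proof of Theorem 1}

Suppose that the theorem is false. Then there is a sequence of arrangements,
with $n\to\infty$, each having a set $\Phi$ of $n^{4/3-o(1)}$ incidences that
contains no triangle. By Tarski's transfer principle we may take all
coordinates to be real algebraic. We work in the projective plane and pass to
subsequences freely. Put $t=n^{1/3}$.

We write $X\lesssim Y$ if $X\le t^{o(1)}Y$, uniformly in the objects concerned,
and $X\approx Y$ if also $Y\lesssim X$. A property stated with these symbols
holds for \emph{almost all} members of a set if the implied factors can be
chosen to make the proportion of exceptions less than any prescribed
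$t^{-o(1)}$. The letters $c,C$ denote positive absolute constants.

Members of $\Phi$ are called \emph{flags}. Two distinct points are
\emph{adjacent} if they have flags on the same line. Let $s$ and $t'$ be of the
form $t^{a+o(1)}$ with $a>0$. An \emph{$(s,t')$-system} is a set of flags on a
point set $P$ and a line set $L$ such that
\[
|P|\approx s^2t',\qquad |L|\approx st'^2,
\]
every line has $\approx s$ flags and every point has $\approx t'$ flags. We put
$N=|P|$. Adjacency always refers to the system at hand. Any proportion
$\gtrsim1$ of the flags of a system contains a system with the same parameters:
repeatedly delete points and lines of small degree. By \eqref{st}, almost all
of the original flags have both ends of degree $\lesssim t$, so we have a
$(t,t)$-system to start from.

The absence of triangles is used as follows. Three mutually adjacent points
have flags on one line. Two adjacent points therefore have $\lesssim s$ common
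neighbours, and two non-adjacent points have $\lesssim t'$, at most one on each
line through the first.

Matou\v sek \cite{Ma} proved that for $1\le r\le m/2$, any $m$ points can be
divided into parts of size between $m/r$ and $2m/r$ so that every line meets
$O(\sqrt r)$ parts that it does not contain. This gives Corollary~\ref{cor}
from Theorem~\ref{main}. By duality let $m\ge n$, and by \eqref{st} assume that
$n^2/m$ is large. Take $r=(m/n)^2$. Apart from $m$ incidences, the arrangement
splits into $O(r)$ arrangements of $O(n^2/m)$ points and lines, and the theorem
applies to each. We need the following consequence too.

\begin{lemma}\label{cut}
Take an $(s,t')$-system, and let $\rho\ge1$ be such that $s/\rho$ is at least a
fixed positive power of $t$. Its points can be divided into $\lesssim\rho^2$
parts so that every line meets at most $\max(1,\rho/4)$ parts that it does not
contain, and almost all flags lie in $(s/\rho,t')$-systems, at most one on each
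part.
\end{lemma}

\begin{proof}
Take $r=c\rho^2$, or a single part if $\rho$ is bounded. At most $N$ flags have
a line containing the part of their point. The others are spread over
$\lesssim\rho|L|$ pairs (line, part), so almost all lie in pairs with
$\gtrsim s/\rho$ flags. By \eqref{st}, pairs with more than $ys/\rho$ flags
hold $\lesssim s^2t'^2/y^2+N$ flags in total. Keep the pairs with
$\approx s/\rho$ flags and delete points and lines of small degree in each
part. By \eqref{st}, a nonempty remainder has the size of a system.
\end{proof}

By duality we can reduce the second parameter in the same way.

\subsection{Cells}

Fix a real number field containing the coordinates. At a place $v$ use the
absolute value extending the usual or a $p$-adic one, and let $w_v$ be the local
degree divided by the global degree. Vectors have the Euclidean norm at
infinite places and the maximum norm at finite places. The \emph{height} of a
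point or line with homogeneous coordinates $p$ is $\sum_vw_v\log\|p\|_v$. Put
\[
d_v(p,q)=\frac{\|p\times q\|_v}{\|p\|_v\|q\|_v},\qquad
d_v(p,\ell)=\frac{|\ell(p)|_v}{\|p\|_v\|\ell\|_v}.
\]
Both are at most $1$. The first is a metric on points, and on lines, and it is
an ultrametric at finite places. The identity
$\ell\times(p\times q)=\ell(q)p-\ell(p)q$ gives
\begin{equation}\label{join}
d_v(\ell,pq)\le 2\max\big(d_v(p,\ell),d_v(q,\ell)\big)/d_v(p,q).
\end{equation}

A \emph{site} is a pair $\omega=(v,\delta)$ where $\log(1/\delta)$ is an
integer power of $10$. If $v$ is infinite, $\log(1/\delta)$ will be at least a
fixed positive power of $t$. Factors such as the $2$ in \eqref{join}, or $|L|$
from repeated use of the triangle inequality, are thus absent at finite places
and are absorbed by any fixed power of $\delta$ at infinite ones. Two objects
are \emph{close} at $\omega$ if their distance is at most $\delta^{1/6}$.

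\begin{lemma}\label{cells}
There are an $(s,t)$-system with $s=t^{\sigma+o(1)}$, $0<\sigma\le10^{-4}$, a
set of sites, and a family of $\approx s^3$ subsets of $P$, called
\emph{cells}, with the following properties.
\begin{itemize}
\item Each cell belongs to a site, and each site has a cell. The cells of
$(v,\delta)$ have diameter at most $\delta$ and mutual distances at least
$\delta^{1/5}$.
\item Each cell has $\approx t$ points, and each of them is adjacent to
$\approx t$ points of the cell.
\item Two distinct points, two distinct lines, or a point and a line not
containing it, are close at $\lesssim1$ sites.
\end{itemize}
In addition, one of the following holds.
\begin{itemize}
\item[\rm(G)] For $j=2,3$ and $1\le r\le s$, there are
$\lesssim r^{-1/4}Ns^j$ tuples $(p,B_1,\dots,B_j)$ of a point and $j$ cells
containing it such that $|B_1\cap\dots\cap B_j|>rt/s^{2j-2}$.
\item[\rm(K)] $P$ is divided into $\lesssim t^{0.34}$ \emph{columns}. A line
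has $\lesssim1$ flags in each column. For each column $Y$ and point
$q\notin Y$, there are $\lesssim1$ cells that contain $q$ and meet $Y$.
\end{itemize}
\end{lemma}

The symmetric construction of \cite{SoT} is a model for (G), and the grid
$[s]\times[st]$ is a model for (K). We first derive a contradiction from
Lemma~\ref{cells}, and prove the lemma in Sections~\ref{heights}
and~\ref{final}.

Two points share $\lesssim1$ cells, so each point lies in $\lesssim s$ cells.
Let $\mu$ and $\nu$ be the uniform probability measures on $P$ and $L$, and
write $\E_B=s^{-3}\sum_B$. At a site $(v,\delta)$, join two lines if their
distance is at most $\delta^{1/2}$, and call the components \emph{classes}.
Using $\delta^{1/4}$ instead gives the \emph{coarse classes}. Two lines in a
coarse class are close.

Call a point \emph{near} to a cell $B$ if it is within $\delta^{1/3}$ of $B$,
and \emph{far} otherwise. By \eqref{join}, all lines joining a given far point
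to $B$ belong to one class. There are $\approx s^3t^2$ adjacent pairs, each
close at $\lesssim1$ sites. Hence, on average over $B$, there are
$\lesssim t^2$ adjacent pairs $(x,q)$ with $x\in B$ and $q$ near to $B$.

\begin{lemma}\label{tail}
Let $y_B(q)$ be $s/t$ times the number of points of $B$ adjacent to $q$. Then
$\int y_B^2\,d\mu\lesssim1$, and for $r\ge1$,
\[
\E_B\int y_B^2\,\one[r\le y_B\le s/r]\,d\mu\lesssim r^{-1/3}.
\]
\end{lemma}

\begin{proof}
Let $d(q)=ty_B(q)/s$, so that $\int y_B^2\,d\mu\approx t^{-3}\sum_qd(q)^2$. The
first bound follows by counting common neighbours of pairs in $B$. In the
second, near points contribute $\lesssim t^3/r$ to $\sum d(q)^2$ on average.

Let $e_B(\xi)$ count the flags with point in $B$ and line in the class $\xi$.
By Cauchy--Schwarz, $\sum_\xi e_B(\xi)^2$ is at most $|B|$ times the number of
pairs of flags with a common point in $B$ and lines in the same class. Summed
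over $B$, the latter number is $\lesssim Nt^2+Nts$. Thus
\[
\E_B\sum_\xi e_B(\xi)^2\lesssim t^4/s,\qquad \sum_\xi e_B(\xi)\lesssim t^2 .
\]
Consider far points with $y\le y_B<2y$, and put $d=yt/s$ and $k=y^{2/3}$. By
\eqref{st}, lines with more than $k$ flags in $B$ hold $\lesssim t^2/k^2$ flags
in $B$. Points that get half of their neighbours in $B$ from these lines
contribute $\lesssim dst^2/k^2=t^3y^{-1/3}$. Every other point lies, for some
dyadic $k'\le k$, on $\gtrsim d/k'$ lines with about $k'$ flags in $B$, all in
one class $\xi$. There are $O(e_B(\xi)/k')$ such lines in $\xi$, so
\eqref{st} allows $\lesssim ke_B(\xi)^2/d^3+e_B(\xi)/d$ such points. Their
average contribution is $\lesssim kt^4/(sd)+t^2d\le t^3(y^{-1/3}+1/r)$. Now sum
over dyadic $y$.
\end{proof}

We regard kernels as operators between $L^2$ spaces, so that $\|\cdot\|_2$ is
the Hilbert--Schmidt norm. If $|W|\le1$ and the spaces have mass $\lesssim1$,
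then \emph{cutting $W$ at $\eta$} means splitting its singular value
decomposition as $W=W^\sharp+W^\flat$, with the singular values above $\eta$ in
$W^\sharp$. Then $W^\sharp$ is a sum of $\lesssim\eta^{-2}$ products
$g\otimes g'$ with $|g|,|g'|\lesssim\eta^{-1}$. Also $\|W^\flat\|_\op\le\eta$,
and the rows and columns of $W^\flat$ have $L^2$ norm $\lesssim1$. For a map
$\phi$ into a Hilbert space put $C_\phi(x,x')=\ip{\phi(x)}{\phi(x')}$. Two
applications of Cauchy--Schwarz give
\begin{equation}\label{cs}
\Big|\iint W(x,p)\ip{\phi(x)}{\psi(p)}\Big|
\le\|W\|_2\,\|C_\phi\|_2^{1/2}\,\|C_\psi\|_2^{1/2}.
\end{equation}

Let $A(p,q)=s$ for adjacent points and $0$ otherwise. On $L^2(\mu)$ we have
\begin{gather}
\|A\|_\op\lesssim1,\qquad A^2(p,q)\lesssim1\ \ (p\ne q),\qquad
A^2(p,p)\lesssim s,\label{codeg}\\
\ip f{Af}\ge\frac s{N^2}\sum_\ell\Big(\sum_{\text{flags }(p,\ell)}f(p)\Big)^2
-\frac{t^{o(1)}}s\|f\|_2^2.\label{psd}
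\end{gather}
There are $\lesssim s^3|L|$ mutually adjacent triples, so
\begin{equation}\label{few}
\operatorname{tr}A^3\lesssim s/t.
\end{equation}

Below, a \emph{hierarchy} $a_1\ll a_2\ll\cdots$ is a finite list of fixed
positive powers of $t$. Each is a sufficiently high power of the preceding one,
and the last is a sufficiently small power of $s$.

\subsection{Triangles in case (G)}

The next lemma says that a map of small operator norm has small averages over
most members of a roughly pairwise independent family.

\begin{lemma}\label{sample}
Let $X$ and $I$ be measure spaces of mass $\lesssim1$, and write $\E_i$ for the
integral over $I$. Let $f_i\ge0$ be functions on $X$ with $\E_if_i\lesssim1$
pointwise and $\int f_i\lesssim r$, where $r\ge1$. Let $0<\eta\le1$ and
\[
\chi=\E_{i,j}\ip{f_i}{f_j}\one\big[\ip{f_i}{f_j}>\eta^{-1/2}\big].
\]
If $\phi$ maps $X$ to a Hilbert space, $\int\|\phi\|^2\lesssim1$, and
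$\|\int g\phi\|\lesssim\eta\|g\|_2$ for all $g$, then
\[
\E_i\sup_{|u|\le1}\Big\|\int uf_i\phi\Big\|\lesssim r(\eta+\chi)^{1/8}.
\]
\end{lemma}

\begin{proof}
Replacing $\phi$ by zero where $\|\phi\|>y=(\eta+\chi)^{-1/4}$ costs
$\lesssim1/y$. Put $b_i=\int u_if_i\phi$ with $|u_i|\le1$, so that
$\|b_i\|\lesssim ry$. The operator $g\mapsto(\int u_if_ig)_i$ has norm
$\lesssim\sqrt r$, whence $\|C_b\|_2\lesssim r\eta$. Since
$\E_i\|b_i\|^2=\int\ip\phi{\E_iu_if_ib_i}$,
\[
\big(\E_i\|b_i\|^2\big)^2\lesssim\E_{i,j}\ip{f_i}{f_j}|\ip{b_i}{b_j}|
\lesssim r\eta^{1/2}+\chi r^2y^2.\qedhere
\]
\end{proof}

Fix a hierarchy $r\ll r'\ll\eta^{-1}\ll\eta'^{-1}\ll\theta^{-1}$. Put
$f_B=s^2\one_B$ and $\mu_B=f_B\mu$. Call a pair of cells \emph{regular} if they
share at most $rt/s^2$ points. By (G), Lemma~\ref{sample} applies to $(P,\mu)$
with all the $f_B$, and to $(B,\mu_B)$ with the $f_{B'}$ for which $(B,B')$ is
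regular. Its bound is $r$ times a positive power of the operator norm bound, on
average over $B$ in the second case.

Let $W_B$ be the indicator of the adjacent pairs in $B$, and set
\[
F=s\sum_{B'}W_{B'}=\E_{B'}(f_{B'}\otimes f_{B'})W_{B'},\qquad
F_B=s\sum_{(B,B')\text{ regular}}W_{B'}.
\]
Then $0\le F_B\le F\lesssim A$ pointwise. For kernels $Z_B$ and $\Psi$ define
\[
\Lambda(Z_B,\Psi)=\E_B\iint W_B(x,p)\ip{Z_B(x,\cdot)}{\Psi(p,\cdot)}
\,d\mu_B(x)\,d\mu_B(p).
\]
Write $A=A_++A_-$, where $A_+$ takes the eigenvalues above $\theta$. By
\eqref{psd}, $\|A_-\|_\op\le\theta$. Since $A^2-A_\pm^2$ is positive
semidefinite, \eqref{codeg} shows that $\psi(p)=A_\pm(p,\cdot)$ has
$\|C_\psi\|_2\lesssim1$ on each $(B,\mu_B)$.

The function $F\one$ is nonnegative, $\lesssim1$, and has mean $\gtrsim1$. So
\eqref{psd} and Cauchy--Schwarz give
\[
\Lambda(F,A_+)=\operatorname{tr}(FA_+F)\ge\ip{F\one}{A_+F\one}\gtrsim1.
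\]
By \eqref{few}, $\Lambda(F_B,A)\lesssim s/t$. We get a contradiction by showing
that $\Lambda(F-F_B,A_+)$ and $\Lambda(F_B,A_-)$ are $\lesssim r^{-c}$ in
absolute value.

\medskip\noindent\emph{The irregular pairs.}
Split $(F-F_B)(x,q)$, for $x\in B$, into three kernels $Z$, according as
$y_B(q)$ is below $r^{1/8}$, above $sr^{-1/8}$, or in between. We have
$\int Z(x,q)\,d\mu_B(x)\lesssim y_B(q)$ and $0\le ZZ^*\lesssim A^2$ pointwise.
Hence
\[
\|ZZ^*\|_2^2\lesssim\int\Big(\int Z(x,q)\,d\mu_B(x)\Big)^2d\mu(q)+s^2/t.
\]
The average over $B$ is $\lesssim r^{1/8}r^{-1/4}$ for the low range by (G),
and $\lesssim r^{-c}$ for the middle range by Lemma~\ref{tail}. Now
\eqref{cs} handles both ranges. In the high range $Z$ has integral
$\lesssim r/s$, because $\int y_B^2\,d\mu\lesssim1$. The rows of $A^2$ have
norm $\lesssim1$, so $|A_+(p,q)|\lesssim\theta^{-3}$. This range therefore
contributes $\lesssim r\theta^{-3}/s$.

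\medskip\noindent\emph{The small eigenvalues.}
In $\Lambda(F_B,A_-)$, cut the factor $W_B$ at $\eta$. Let $E$ be the operator
absolute value of $W_B^\flat$. Its rows have norm $\lesssim1$. By
Cauchy--Schwarz in an eigenbasis, the contribution of $W^\flat_B$ is at most
$\ip E{F_BF_B^*}^{1/2}\ip E{C_\psi}^{1/2}$, and the second factor is
$\lesssim1$. On $B\times B$,
\[
F_BF_B^*(x,x')=\E_{B',B''}f_{B'}(x)f_{B''}(x')
\int f_{B'}(q)f_{B''}(q)W_{B'}(x,q)W_{B''}(x',q)\,d\mu(q),
\]
where $(B,B')$ and $(B,B'')$ are regular. By (G), the terms with
$\ip{f_{B'}}{f_{B''}}_\mu>r'$ form a nonnegative kernel with integral
$\lesssim r^2r'^{-1/4}$. It is $\lesssim A^2$ pointwise, so its $L^2$ norm is
$\lesssim r'^{-c}$. The other terms contribute to $\ip E{F_BF_B^*}$ at most
\begin{equation}\label{twoside}
r'\,\E_{B',B''}\sup_{|u|,|u'|\le1}
\big|\ip{uf_{B'}}{E(u'f_{B''})}_{\mu_B}\big|.
\end{equation}
Let $\alpha=\sup_{|u|\le1}\|E(uf_{B'})\|_2$. By Lemma~\ref{sample},
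$\E_{B,B'}\alpha\lesssim r\eta^c$. For every $x'$ we have
\[
\int f_{B'}(x)\ip{E(x,\cdot)}{E(x',\cdot)}^2\,d\mu_B(x)\lesssim\alpha .
\]
As an operator from $L^2(\mu_B)$ to $L^2(f_{B'}\mu_B)$, therefore, $E$ has norm
$\lesssim(r\alpha)^{1/4}$, and its Hilbert--Schmidt norm is $\lesssim\sqrt r$.
Outside a set of pairs $(B,B')$ of mass $\lesssim\eta^c$, this operator norm is
$\lesssim\eta^c$, and we apply Lemma~\ref{sample} again, to
$x'\mapsto r^{-1/2}E(\cdot,x')$ and the $f_{B''}$. For an exceptional pair the
average over $B''$ is $\lesssim r$. So \eqref{twoside} is $\lesssim r'^C\eta^c$
on average over $B$.

The contribution of the $W_B^\sharp$ is at most $\eta^{-C}$ times an expression
\[
\Big|\E_{(B,B')\text{ regular}}\iint g_B(x)f_B(x)\,W_{B'}(x,q)\,z_B(q)
\,d\mu_{B'}(x)\,d\mu_{B'}(q)\Big|,
\]
where $|g_B|,|g'_B|\le1$ and $z_B=A_-(g'_Bf_B)$. Here $\|z_B\|_2\lesssim1$ by
\eqref{codeg}, so $\E_{B,B'}\int z_B^2\,d\mu_{B'}\lesssim1$. Cut $W_{B'}$ at
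$\eta'$. The norm of $W^\flat_{B'}(g_Bf_B)$ is always $\lesssim r$, and by
Lemma~\ref{sample} on $B'$ it is $\lesssim r\eta'^c$ on average. Thus
$W_{B'}^\flat$ contributes $\lesssim r\eta'^c$. Finally, $W_{B'}^\sharp$
contributes
\[
\lesssim r\eta'^{-C}\,\E_{B'}\sup_{|u|\le1}\Big\|\int uf_{B'}\phi\,d\mu\Big\|,
\qquad \phi(q)=(z_B(q))_B,
\]
with the norm taken with respect to $\E_B$. The map $\phi$ has operator norm
$\lesssim\theta$, so Lemma~\ref{sample} on $P$ bounds this by
$\eta'^{-C}\theta^c$. This finishes case (G).

\subsection{Triangles in case (K)}

Now the cells need not intersect independently. We use the classes of lines
instead. We first show that different sites classify the lines roughly
independently, and that each site resembles a finite plane of order $s$.

\begin{lemma}\label{crt}
For $j\le4$ we have $\sum\nu(\xi_1\cap\dots\cap\xi_j)^{3/2}\lesssim1$, where
the sum is over all $j$-tuples of sites and of coarse classes at those sites.
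The same therefore holds for classes.
\end{lemma}

\begin{proof}
Let $L'$ be one of the intersections. Those with $|L'|<s$ contribute
$\lesssim s^{3j}/t$ in total. Otherwise, by \eqref{st}, the set $P'$ of points
with a flag on $L'$ has size $\gtrsim s^{3/2}|L'|^{1/2}\approx N\nu(L')^{1/2}$,
and at least half of the pairs in $P'\times L'$ are not incident. These pairs
are close at all $j$ sites. Hence $\sum|P'||L'|\lesssim N|L|$.
\end{proof}

A flag $(p,\ell)$ with $p\in B$ is \emph{light} for $B$ if $\ell$ has
$\lesssim1$ flags in $B$.

\begin{lemma}\label{planes}
There is a bipartite graph $\mathcal G$ with $\approx s^4$ edges, degrees
$\lesssim s$ and no $4$-cycle, each of whose edges joins a cell $B$ to a class
$\xi$ of the same site. For every edge there are $\approx t^2/s$ light flags
with point in $B$ and line in $\xi$. The graph uses $\lesssim s$ sites and
$\lesssim s^2$ classes at each.
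\end{lemma}

\begin{proof}
There are $\approx s^3t^2$ triples $(B,p,\ell)$ with $p\in B$ and $(p,\ell)$ a
flag. Almost all are light, by \eqref{st}. A coarse class $\xi$ accounts for
$\lesssim\nu(\xi)s^2t^2$ triples, so by Lemma~\ref{crt} almost all triples lie
in coarse classes of measure $\lesssim s^{-2}$.

Next consider the classes with $e(\xi)\le t^2/(sy^3)$ light flags in $B$. Each
of these flags $(p,\ell)$ gives $\gtrsim s$ adjacent pairs $(p,q)$ on $\ell$.
Near points $q$ account for $\lesssim t^2$ pairs on average. Points $q$ in at
most $t/(sy)$ pairs account for $\lesssim st^2/y$. Any other point lies on
$\gtrsim t/(sy)$ of these lines within one class, so by \eqref{st} such points
account for
\[
\lesssim\sum_\xi\big(e(\xi)^2(sy/t)^2+e(\xi)\big)\lesssim st^2/y+t^2
\]
pairs. Thus almost all triples belong to pairs $(B,\xi)$ with $\gtrsim t^2/s$
light flags.

Take as edges those of these pairs whose coarse class has measure
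$\lesssim s^{-2}$. Each has $\nu(\xi)\approx s^{-2}$ and $\approx t^2/s$ light
flags. This gives the number of edges and the degree bounds. There are
$\lesssim s^2$ classes at each site, and $\lesssim s^3$ in all by
Lemma~\ref{crt}. A coarse class contains $\lesssim1$ of them; keep one of
largest degree. By \eqref{join} and the separation of cells, two classes joined
to the same two cells lie in one coarse class. So no $4$-cycle remains. Delete
vertices of small degree until all degrees are $\gtrsim s$. Each remaining site
then has $\gtrsim s^2$ cells, so there are $\lesssim s$ sites.
\end{proof}

Consider quadruples $(B,x,p,\ell)$, where $x,p\in B$ are adjacent and
$(p,\ell)$ is one of the light flags of an edge of $\mathcal G$ at $B$. There
are $\approx s^3t^3$ of them, and only $\lesssim s^2t^3$ have $x,p$ in one
column. We make three selections among the rest, each keeping a proportion
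$\gtrsim1$.

First, a \emph{block} is a pair $b=(B,Y)$ of a cell and a column, with sides
$S_b=B\cap Y$ and $T_b=B\setminus Y$. A quadruple belongs to the block with
$x\in S_b$. By dyadic pigeonholing, keep $J$ columns of comparable size and
blocks with $|S_b|\approx m$. Discard blocks with far fewer quadruples than the
average. Then $J|Y|\approx N$, $|T_b|\approx t$, and there are
$\approx s^3t/m$ blocks. By (K) each column has $\lesssim s^2$ blocks, so
$m\gtrsim|Y|/s$. Two points share $\lesssim1$ cells, so
$s^3tm\lesssim J|Y|^2$. Therefore
\[
m\approx|Y|/s,\qquad |Y|\ge t^{0.6}.
\]
In particular, a column has $\lesssim s$ blocks at each site, and a cell has
blocks in a proportion $\lesssim1/s$ of the columns. Let $I_Y$ be the set of
blocks of $Y$, each given mass $s^{-2}$, and let $\E_Y$ average over the $J$
columns.

Second, by (K) a point lies in $\lesssim1$ of the sets $T_b$ with $b\in I_Y$.
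Keep it only in the one where it has most quadruples. These sets are now
disjoint for each $Y$.

Third, for each column $Y$ and class $\xi$ keep just one block
$\beta_Y(\xi)\in I_Y$ whose cell is joined to $\xi$, if there is one, and the
quadruples of that block with $\ell\in\xi$. To see that the best choice keeps
enough, note that a pair $(b,\xi)$ has $\lesssim mt^2/s$ quadruples, out of
$\approx Js^3\cdot mt^2/s$. There are $\lesssim Js^3$ pairs of distinct blocks
with the same column and site, and each has at most one common class. So only
$\lesssim Js^3/y$ pairs $(b,\xi)$ have more than $y$ competitors.

Put $I_Y(\ell)=\{\beta_Y(\xi):\ell\in\xi\}$, a set with at most one block from
each site. For a function $T$ on $I_Y^j$, let $\|T\|_\square$ be the supremum
of $|\int T\cdot(u_1\otimes\dots\otimes u_j)|$ over $|u_i|\le1$.

\begin{lemma}\label{transfer}
Let $j\le4$ and $s^{-1/100}\le\theta\le1$. If the functions $T_Y$ on $I_Y^j$
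satisfy $\|T_Y\|_2\le1$, $\|T_Y\|_\infty\le s^{1/100}$ and
$\|T_Y\|_\square\le\theta$, then
\[
\Big|\E_Y\E_{\ell\in L}\,s^{-j}\sum_{b_1,\dots,b_j\in I_Y(\ell)}
T_Y(b_1,\dots,b_j)\Big|\lesssim\theta^c.
\]
\end{lemma}

\begin{proof}
Within one site give each class of $\mathcal G$ mass $s^{-2}$ and each block
mass $s^{-1}$. Pushing densities forward by $\beta_Y$ is the operator
\[
U_Yu(b)=s^{-1}\sum_{\beta_Y(\xi)=b}u(\xi).
\]
It contracts $L^1$ and has norm $\lesssim1$ on $L^2$ and $L^\infty$. Two classes
have at most one common cell, and it has blocks in a proportion $\lesssim1/s$
of the columns. Hence $Q=\E_YU_Y^*U_Y$ is the sum of a kernel $Q_0$ with
entries $\lesssim1$ and a diagonal operator of norm $\lesssim1/s$. In
particular,
\begin{equation}\label{lin1}
\E_Y\|U_Yu\|_2\lesssim\|u\|_1+s^{-1/2}\|u\|_2.
\end{equation}
For a $j$-tuple of sites, write $\mathbf U_Y$ for the tensor product of these
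operators. If $Z_Y$ are sets of $j$-tuples of blocks with average measure $z$,
then
\begin{equation}\label{lin2}
\|\E_Y\mathbf U_Y^*\one_{Z_Y}\|_2^2\lesssim z^2+z/s.
\end{equation}
Indeed, expand the square over pairs of columns $Y,Y'$. Pairs of tuples whose
cells differ in every coordinate give at most $z^2$, as two cells have at most
one common class. For a given tuple in $Y$, the other terms involve a
proportion $\lesssim1/s$ of the columns $Y'$.

Let $\pi(\xi_1,\dots,\xi_j)=s^{2j}\nu(\xi_1\cap\dots\cap\xi_j)$, a density of
mass at most $1$. Write $\mathbf E$ for $\E_Y$ combined with $s^{-j}$ times the
sum over tuples of sites. We must bound $\mathbf E\ip{T_Y}{\mathbf U_Y\pi}$.
Lemma~\ref{crt} says that $\mathbf E\int\pi^{3/2}\lesssim1$. So the part of
$\pi$ exceeding $R$ has average mass $\lesssim R^{-1/2}$.

For $1\le R\le s^{1/10}$ let $\pi_R=\pi\one[R<\pi\le2R]$ and
$f=\mathbf U_Y\pi_R$. Apply \eqref{lin2} to the sets where $f>K\sqrt R$, with
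$K=t^{o(1)}$ large. Since $\|\pi_R\|_2^2\le2R$, the average mass of $f$ on
these sets lies between $K\sqrt R\,z$ and
$t^{o(1)}\sqrt R\,(z+\sqrt{z/s})$. It is therefore $\lesssim\sqrt R/s$.

To bound the rest of $f$, let $f_i$ be its marginal on the first $i$
coordinates, so that $f_0\le1$. Where $f>\rho\ge1$, some $i$ has
$f_i>\rho^{1/j}f_{i-1}$. For fixed earlier coordinates this happens on a set of
measure at most $\rho^{-1/j}$ in coordinate $i$. Apply Cauchy--Schwarz and
\eqref{lin1} in that coordinate, and Minkowski's inequality in the others:
\[
\mathbf E\int f\,\one[f>\rho]\lesssim\rho^{-1/(2j)}
\big(\mathbf E\|\pi_R\|_1+Rs^{-1/2}\big)\lesssim\rho^{-1/8}R^{-1/2}.
\]
Thus $\mathbf E\int f^2\one[f\le K\sqrt R]\lesssim R^{-1/16}$. Now fix
$R=\theta^{-1/100}$ and sum over the dyadic levels above it. We obtain
\[
\mathbf U_Y\pi=\mathbf U_Y(\pi\one[\pi\le R])+f'+f'',\qquad
\mathbf E\|f'\|_2^2\lesssim R^{-1/16},\quad
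\mathbf E\|f''\|_1\lesssim s^{-1/20}.
\]

At each site let $\Pi_Y$ project onto the eigenvectors of $U_YQ_0U_Y^*$ with
eigenvalue above $\lambda=R^{-4}$. Its kernel is $\lesssim\lambda^{-2}$, and
$\|(I-\Pi_Y)U_YQ^{1/2}\|_\op^2\lesssim\lambda$. Splitting $u$ at the eigenvalue
$\sqrt\lambda$ of $Q$ gives
\[
\E_Y\|(I-\Pi_Y)U_Yu\|_2^2\lesssim\sqrt\lambda\,\|u\|_2^2.
\]
Let $T'_Y$ be $T_Y$ with $\Pi_Y$ applied in each coordinate. Use the last bound
one coordinate at a time on $\pi\one[\pi\le R]$, whose squared norm is at most
$R$. Together with the bounds on $f'$ and $f''$, it shows that
$|\mathbf E\ip{T_Y-T'_Y}{\mathbf U_Y\pi}|\lesssim R^{-c}$.

Finally, $\mathbf E\ip{T'_Y}{\mathbf U_Y\pi}=\E_Y\E_\ell\int T_Y\,k^{\otimes j}$.
Here $k$ equals, at each site, the row of $\Pi_Y$ indexed by the block of
$I_Y(\ell)$ there, or zero if there is none. As $|k|\lesssim\lambda^{-2}$, this
is $\lesssim R^{32}\theta$.
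\end{proof}

We can now count triangles. Fix a hierarchy
$\eta^{-1}\ll r\ll y\ll\theta^{-1}$. Errors that are a fixed negative power of
$s$ times a power of these parameters will be called \emph{negligible}.

Let $\Phi_Y$ consist of the light flags $(p,\ell)$ with $p\in T_b$ and
$b\in I_Y(\ell)$, and define $A_Y\le A$ from these flags alone. It satisfies
\eqref{codeg}, and \eqref{psd} with the flags of $\Phi_Y$. Let $\mu_Y$ be
uniform on $Y$, and put $f_b=s\one_{S_b}$ and $f'_b=s^2\one_{T_b}$. Let $W_b$
be the indicator of adjacency between $(S_b,f_b\mu_Y)$ and $(T_b,f'_b\mu)$.
Call $(b,b')$ \emph{regular} if $b\ne b'$ and $\ip{f'_b}{Af'_{b'}}\le r$. For
families of kernels $V,V'$ on the blocks define
\[
\Lambda(V,V')=\E_Y\,s^{-4}\!\!\sum_{(b,b')\text{ regular}}\int f_bf_{b'}(x)\,
\ip{f'_bV_b(x,\cdot)}{A_Y(f'_{b'}V'_{b'}(x,\cdot))}\,d\mu_Y(x).
\]
By \eqref{few}, $0\le\Lambda(W,W)\lesssim s/t$.

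Cut each $W_b$ at $\eta$. To bound $\Lambda(V,W^\flat)$ when
$\|V_b\|_2\lesssim1$, apply \eqref{cs} for each $b$, with
$\psi(p)=A_Y(p,\cdot)$ and
$\phi(x)=s\sum_{b'}W^\flat_{b'}(x,\cdot)$, summing over regular pairs $(b,b')$.
Since the $T_{b'}$ are disjoint,
$C_\phi=\sum_{b'}W_{b'}^\flat W_{b'}^{\flat*}$. Distinct points share
$\lesssim1$ blocks, so
$s^{-2}\sum_b\|C_\phi\|_2^2\lesssim\eta^2+s^3/|Y|$. It follows that
\begin{equation}\label{upper}
|\Lambda(W^\sharp,W^\sharp)|\lesssim\eta^{1/2}.
\end{equation}

Write $W_b^\sharp=\sum_ag_{b,a}\otimes g'_{b,a}$. On the indices $i=(b,a)$ and
$i'=(b',a')$, each of mass $s^{-2}$, define
\[
G(i,i')=\ip{f_bg_i}{f_{b'}g_{i'}}_{\mu_Y},\qquad
H(i,i')=\ip{f'_bg'_i}{A_Y(f'_{b'}g'_{i'})}.
\]
Let $H^0$ be the restriction of $H$ to regular pairs. Then
$\Lambda(W^\sharp,W^\sharp)=\E_Y\ip G{H^0}$.

The kernel $G$ is positive semidefinite. Its part with $b=b'$ has negligible
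$L^1$ norm. Its part with $b\ne b'$ has $L^2$ norm $\lesssim\eta^{-C}$, again
because distinct points share $\lesssim1$ blocks. By \eqref{psd} the negative
eigenvalues of $H$ are negligible. Moreover,
$\ip{f'_b}{Af'_{b'}}\lesssim\int f'_{b'}y_B\,d\mu$, where $B$ is the cell of
$b$. Split $y_B$ at $\sqrt r$ and $s/\sqrt r$. For an irregular pair with
$b\ne b'$, the low range supplies less than half of this integral. Each cell
has $\lesssim t/m$ blocks, so averages over blocks are dominated by averages
over cells. By Lemma~\ref{tail} and the disjointness of the $T_{b'}$,
\begin{equation}\label{hsplit}
H=H^0+H^1+H^2,\qquad \E_Y\|H^1\|_2^2\lesssim r^{-c},\qquad
\|H^2\|_1\text{ negligible}.
\end{equation}

Write $H^0=H_++H_-+Z$, taking the eigenvalues above $\theta$, below $-\theta$,
and in between. All three kernels are $\lesssim r^C/\theta$, and the rows of
$Z$ have $L^2$ norm $\lesssim r^C$. We claim that
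\begin{equation}\label{claim}
|\E_Y\ip ZH|\lesssim y^{-c}.
\end{equation}
For a line $\ell$, restrict to the indices with $b\in I_Y(\ell)$ and give each
mass $1/s$. Let $\gamma(i)$ be the sum of $g'_i(p)$ over the flags
$(p,\ell)\in\Phi_Y$ with $p\in T_b$. These flags are light, so
$|\gamma|\lesssim1/\eta$. Up to a negligible error from $b=b'$,
\[
\ip ZH=\frac{s^3|L|}{N^2}\,\E_\ell\ip\gamma{Z\gamma},
\qquad\text{and}\qquad \frac{s^3|L|}{N^2}\approx1 .
\]
Put $Z_1=Z\one[|Z|\le y]$ and $Z_2=Z-Z_1$. On the restricted space,
\[
|\ip\gamma{Z\gamma}|\le\|\gamma\|_2\|Z_1\gamma\|_2+|\ip\gamma{Z_2\gamma}|,
\qquad
\|Z_1\gamma\|_2^2\le\|\gamma\|_2^2\|ZZ_1\|_2+|\ip{Z_2\gamma}{Z_1\gamma}|.
\]
For each choice of the labels $a$, apply Lemma~\ref{transfer}, after rescaling,
to
\[
|Z_2(i_1,i_2)|,\qquad |Z_2(i_1,i_2)Z(i_1,i_3)|,\qquad
Z(i_1,i_2)Z_1(i_2,i_3)Z_1(i_3,i_4)Z(i_4,i_1).
\]
The first two have $L^2$ norm $\lesssim r^C$ and $L^1$ norm $\lesssim r^C/y$.
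The third, which sums to $\|ZZ_1\|_2^2$, has $L^2$ norm $\lesssim r^Cy^2$ and
$\|\cdot\|_\square\lesssim r^C\theta$. The total bound is
$r^Cy^{-c}+y^C\theta^c$, which proves \eqref{claim}.

We have $\|Z\|_2^2=\ip Z{H^0}$ and $\|H_-\|_2^2=\ip{H_-}{H^0}$, and
$\ip{H_-}H$ is bounded above by a negligible quantity. So \eqref{hsplit} and
\eqref{claim} give
\[
\E_Y\big(\|Z\|_2^2+\|H_-\|_2^2\big)\lesssim r^{-c}.
\]
Let $z(i)=\int f_bg_i\,d\mu_Y$. Both $G-z\otimes z$ and $H_+$ are positive
semidefinite. Consequently
\[
\E_Y\ip G{H^0}\ge\E_Y\ip G{H_+}-r^{-c}\ge\E_Y\ip z{H_+z}-r^{-c}
\ge\E_Y\ip z{Hz}-2r^{-c}.
\]
Put $u=s\sum_b\int W_b(x,\cdot)\,d\mu_Y(x)$, so that $0\le u\lesssim1$, and
define $u^\sharp$ likewise from $W^\sharp$. Then
$\ip z{Hz}=\ip{u^\sharp}{A_Yu^\sharp}$ and $\|u-u^\sharp\|_2\lesssim\eta$. The
quadruples that we kept give
$\E_Y\sum_{(p,\ell)\in\Phi_Y}u(p)\gtrsim Nt$. By \eqref{psd} and
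Cauchy--Schwarz, $\E_Y\ip u{A_Yu}\gtrsim1$. Hence
$\Lambda(W^\sharp,W^\sharp)\gtrsim1$, contradicting \eqref{upper}. This
finishes case (K).

\subsection{Heights}\label{heights}

It remains to prove Lemma~\ref{cells}. By Lemma~\ref{cut}, take a
$(t^{0.0001},t)$-system. As long as possible, remove the points on an
irreducible complex curve of degree at most $t^{0.01}$ that contains at least
$t^{2/3}$ of the remaining points. This uses at most $t^{0.34}$ curves. If half
of the points are left, keep those. Otherwise keep a proportion $\gtrsim1$ that
were removed on curves of comparable degrees. Applying B\'ezout's theorem when
these degrees are a positive power of $t$, we reach one of two situations.
\begin{itemize}
\item[(G$'$)] For some fixed $\kappa>0$, every curve of degree at most
$t^\kappa$ contains at most $t^{0.7}$ points.
\item[(K$'$)] The points are divided into at most $t^{0.34}$ columns $Y$. Each
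lies on an irreducible curve $\Gamma_Y$ of degree $\lesssim1$ that contains no
other point of $P$. A line has $\lesssim1$ flags in each column.
\end{itemize}
For (K$'$) we deleted the $\lesssim t^{0.68}$ points that lie on two curves and
the flags whose line is the curve of their point. Both situations pass to
subsystems. We now have an $(S,t)$-system with $S\le t^{0.0001}$, and in case
(G$'$) we use Lemma~\ref{cut} to make $S\le t^{\kappa/2}$.

\begin{lemma}\label{generate}
Take an $(s,t')$-system whose implied factors are at most $K$, where
$2\le K\le t^{o(1)}$. If a set $U$ of at least $N/\sqrt{\min(s,t')}$ points has
heights at most $H$, then at least $K^{-C}N$ points have heights $O(H+1)$.
\end{lemma}

\begin{proof}
Choose uniformly $p\in U$, then a flag $(p,\ell)$, then another flag
$(q,\ell)$. The probability that $\ell$ has only one flag in $U$ is
$\lesssim|L|/(|U|t')$. Each value of $(q,\ell)$ has probability
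$\lesssim1/(|U|t')$, and $N/(|U|t')$ is at most a negative power of $t$. So with
probability $1-o(1)$ the point $q$ lies on two lines spanned by $U$, and then it
has height $O(H+1)$. By the bounds on common neighbours, two independent copies
of $q$ coincide with probability at most $K^C\big(1/N+1/(|U|t')\big)\le2K^C/N$.
Now apply Cauchy--Schwarz.
\end{proof}

With $K$ and $C$ as in this lemma for our $(S,t)$-system, let $h-1$ be the
infimum of the numbers $H$ such that, in some real algebraic projective
coordinates, at least $K^{-C}N$ points have heights at most $H$. We have no
upper bound on $h$ and will not need one. Choose coordinates in which that many
points have heights at most $h$, and pass to a subsystem on them. Its lines have
heights $O(h)$. In case (K$'$), delete the columns with at most
$(\deg\Gamma_Y)^2$ points. Each remaining curve is determined by $\lesssim1$
points, so by Cramer's rule its equation has height $\lesssim h$.

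Now take an induced subgraph of the flag graph that maximizes
$e/V^{1+1/\log t}$, where $e$ is its number of edges and $V=t|P|+S|L|$. Then
$e\gtrsim V$, and every vertex set carrying a proportion $x\le1/2$ of $V$ has
at least $cxe/\log t$ edges leaving it. By \eqref{st} this subgraph is again an
$(S,t)$-system. By Cheeger's inequality \cite{Ch}, the random walk $M$ that goes
from a point to a line to a point has spectral gap $\gtrsim1$. We work in this
system for the rest of the subsection. Expectations refer to a uniformly random
flag $(p,\ell)$ and a uniformly random other flag $(q,\ell)$.

We allow ourselves to replace the norm at finitely many places by
$x\mapsto\|g_vx\|_v$, with $g_v\in SL_3$ over the algebraic closure of the
completion. Let $\lambda_v=\log(1/d_v)$, and let $\lambda'_v$ be the same
quantity in the new norms. By the product formula, for distinct $p,q$ on $\ell$,
\begin{equation}\label{star}
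\Delta(p,q):=\sum_vw_v\lambda'_v(p,q)=\zeta(p,\ell)+\zeta(q,\ell),
\end{equation}
where $\zeta(p,\ell)$ is the new height of $p$ minus half the new height of
$\ell$. Put $H=\E\Delta(p,q)$. At an infinite place, unit vectors satisfy
$\lambda'_v\ge|\ip pq|^2/2$, and the mean of $|\ip pq|^2$ over many vectors in a
two-dimensional space is at least $1/2-o(1)$. So $H\ge c$.

\begin{lemma}\label{compare}
For any choice of the norms, $H\gtrsim h$.
\end{lemma}

\begin{proof}
For half of the flags, the mean of $\Delta(p,q)$ over $q$ is at most $2H$.
Since $\Delta\ge0$, \eqref{star} gives $\zeta(p,\ell)\le2H$ for these flags. Fix
a small $\epsilon>0$. Starting from these flags, use Lemma~\ref{cut} and its
dual to get a chain of $O(1/\epsilon)$ nested systems that ends in a
$(t^\epsilon,t^\epsilon)$-system. At each step reduce one parameter by a factor
at most $t^{\epsilon/5}$. In the last system, which has $\approx t^{3\epsilon}$
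points and lines, $\Delta\le4H$ for all adjacent pairs.

Choose vectors $x_p$ for its points so that, along each edge $pq$ of a spanning
forest of the adjacency graph, $x_p+x_q$ represents a third point $u$ of the
line. Then
$\log\|g_vx_q\|_v-\log\|g_vx_p\|_v=\lambda'_v(u,q)-\lambda'_v(u,p)$. For any
three flags on a line write $x_u=ax_p+bx_q$. Since
$x_u\times x_q=a\,x_p\times x_q$, summing along the forest shows that $a$, and
likewise $b$, has height at most $t^{O(\epsilon)}H$.

Regard all these relations as a linear system with one scalar unknown for each
point. By Cramer's rule its solution space has a basis of height
$t^{O(\epsilon)}H$. Evaluating this basis lifts the points and lines to a real
projective space, with heights $t^{O(\epsilon)}H$, and the original points are
a linear image of the lifted ones.

The Guth--Katz bound \cite{GK}, in the form of \cite{SS}, says that $m$ points
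and $n'$ lines in $\mathbb R^3$, with at most $k$ lines in a plane, have
\[
O\big(m^{1/2}n'^{3/4}+m^{2/3}n'^{1/3}k^{1/3}+m+n'\big)
\]
incidences. We have $\approx t^{4\epsilon}$ flags. Projecting the lift
generically to $\mathbb R^3$, we see that a proportion $\gtrsim1$ of its lines,
and hence of its points, lie in one plane. The linear map back to the original
points is injective on this plane, since it keeps lines distinct. Three of the
coordinates of the lift thus give projective coordinates in which these
original points have heights $t^{O(\epsilon)}H$.

Apply Lemma~\ref{generate} up the chain, and finally in the system used to
define $h$. We get $h\le t^{O(\epsilon)}H$, and $\epsilon$ was arbitrary.
\end{proof}

The next lemma is our substitute for the existence of large primes.

\begin{lemma}\label{deep}
There are a fixed $\gamma>0$ and numbers $a_v\ge\frac12\E\lambda_v(p,q)$, with
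$a_v\ge1$ at infinite places, such that
\[
\E\sum_vw_v\lambda_v(p,q)\,\one\big[\lambda_v(p,q)\ge t^\gamma a_v\big]
\gtrsim h.
\]
\end{lemma}

\begin{proof}
Ignore the finite places where all distinct points have distance $1$, putting
$g_v=1$ and $a_v=0$ there. At each of the finitely many other places, choose
$g_v$ so that
\[
b_v(g)=\E\log\big(\|\ell g^{-1}\|_v/\|\ell\|_v\big)
\]
is nonpositive and as near to its infimum as we please.

To bound $g_v$, let $u_v$ be the supremum of the $u\ge0$ for which some point is
within $e^{-u}$ of the random line with probability above $1/10$. Three
independent lines then have normalized determinant at most $e^{-u}$, up to a
constant at infinite places, with probability above $10^{-3}$. They are
concurrent with probability $o(1)$, since a pencil has $\lesssim N/S$ lines of
$L$. The product formula for the nonzero determinants gives
$\sum w_vu_v\lesssim h$. If $e^\alpha$ is the largest singular value of
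$g^{-1}$, the smallest is at least $e^{-2\alpha}$, so
$b_v(g)\ge0.7\alpha-u_v$. Thus the infimum is finite and
$|\lambda'_v-\lambda_v|\le Cu_v$. Put
\[
a_v=Cu_v+\E\lambda'_v(p,q)+\one[v\text{ infinite}].
\]
Then $\sum w_va_v\lesssim h$, and $|\zeta|\lesssim h$ for every flag.

Suppose that, in the new norm, some point is within $e^{-\tau}$ of the random
line with probability at least $9/10$. Compose $g_v^{-1}$ with the map that
stretches this direction by $e^{2\tau/3}$ and the orthogonal directions by
$e^{-\tau/3}$. This lowers $b_v$ by at least $0.23\tau$, less $\frac12\log2$ at
an infinite place. Hence $\tau<2$ at infinite places, and $\tau$ is as small as
we please at finite places.

For $T\ge0$ define a truncation of $\lambda'_v$ by
\[
k_{v,T}=\min(\lambda'_v,T)=\int_0^T\one[\lambda'_v\ge\tau]\,d\tau
\]
at finite places, and, for unit vectors at infinite places, by
\[
k_{v,T}(p,q)=-\tfrac12\log\big(1-(1-e^{-2T})|\ip pq|^2\big)
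=\sum_{j\ge1}\frac{(1-e^{-2T})^j}{2j}|\ip pq|^{2j}.
\]
Put $k_y=\sum_vw_vk_{v,ya_v}$. This kernel is positive semidefinite, and so is
$k_{y'}-k_y$ for $y'\ge y$. Its diagonal is $\lesssim yh$. Off the diagonal
$k_y\le\Delta$, and
\begin{equation}\label{trunc}
\E(\Delta-k_y)\le D(y)+e^{-y},\qquad
D(y):=\E\sum_vw_v\lambda'_v\one[\lambda'_v\ge ya_v/2].
\end{equation}
It is enough to prove $D(t^\gamma)\gtrsim h$ for some fixed $\gamma>0$ and then
decrease $\gamma$. By Lemma~\ref{compare}, we may assume that
$D(t^\gamma)\le H/4$ eventually for each $\gamma>0$. Then $D(y)\le H/4$ for some
$y=t^{o(1)}$ tending to infinity.

Write $k_y(p,q)=\ip{\phi(p)}{\phi(q)}$. Let $\phi_\ell$ be the mean of $\phi$
over the flags of $\ell$, and let $\bar\phi=\E\phi_\ell$. By \eqref{trunc},
$\E\|\phi_\ell\|^2\ge H/2$. We claim that, up to an arbitrarily small error,
\[
\|\bar\phi\|^2\le(1-c)\,\E\|\phi_\ell\|^2.
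\]
At a finite place the components of $\phi$ are indicators of balls. Apart from
an arbitrarily short range of $\tau$, each ball is missed by the random line
with probability at least $1/10$, and Cauchy--Schwarz applies. At an infinite
place the components are multiples of $(pp^*)^{\otimes j}$. Let $\Pi_\ell$ be
the orthogonal projection onto the two-dimensional space of $\ell$, acting on
the first tensor factor. Then $\Pi_\ell\phi_\ell=\phi_\ell$ and
$\|\E\Pi_\ell\|_\op\le1-e^{-4}/10$. Cauchy--Schwarz applied to
$\|\bar\phi\|^2=\E\ip{\Pi_\ell\bar\phi}{\phi_\ell}$ proves the claim.

So $\phi_0=\phi-\bar\phi$ has $\ip{\phi_0}{M\phi_0}\gtrsim h$ and
$\|\phi_0\|_2^2\lesssim h$. As $M$ is positive semidefinite and has gap
$\gtrsim1$, it follows that $\|M^2(I-M)\phi\|_2^2\gtrsim h$. By the bounds on
common neighbours, $M^2$ differs in operator norm by $\lesssim1/S$ from a kernel
with entries $\lesssim1$. Take a suitable row of that kernel and subtract its
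mean on each line. We get numbers $c_{p,\ell}$ of size $\lesssim1$, with sum
zero on each line, such that
\[
\E_\ell\ \operatorname*{avg}_{p,q}\ c_{p,\ell}\,c_{q,\ell}\,k_y(p,q)\gtrsim h.
\]
Here the inner average is over all pairs of flags on $\ell$, equal ones
included. Replacing $y$ by $\sqrt S$ can only increase the left side. The
diagonal then contributes $\lesssim h/\sqrt S$. But by \eqref{star},
\[
\sum_{p\ne q}c_{p,\ell}\,c_{q,\ell}\,\Delta(p,q)
=-2\sum_pc_{p,\ell}^2\,\zeta(p,\ell),
\]
so $\Delta$ in place of $k_{\sqrt S}$ would contribute only $\lesssim h/S$ off
the diagonal. By \eqref{trunc}, $D(\sqrt S)\gtrsim h$.
\end{proof}

\subsection{Finding the cells}\label{final}

Give the site $(v,\delta)$ the weight $w_v\log(1/\delta)$. By the product
formula, the sites at which two distinct points are close have total weight
$\lesssim h$. The same holds for two distinct lines, and for a point and a line
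not containing it. In case (K$'$) it also holds for the sites at which a given
$q\notin Y$ is within $\delta$ of some point of $Y$: apply the product formula
to the value at $q$ of the equation of $\Gamma_Y$.

A \emph{family of clusters} assigns to finitely many sites $(v,\delta)$ some
sets of points with diameters at most $\delta$ and mutual distances at least
$\delta^{1/5}$. A cluster $B$ has the weight $w_B$ of its site. The next two
lemmas show that clusters containing many adjacent pairs have the right size.

\begin{lemma}\label{det}
Let $D\ge1$ be an integer, and let $Z$ be a set of points of heights at most
$h$, at most $\alpha|Z|$ of which lie on any curve of degree $D$. There is
$Z'\subset Z$ with $|Z\setminus Z'|\le10\alpha|Z|$ such that every family of
clusters in $Z'$, each having at least two points, satisfies
\[
\sum_Bw_B\frac{|B|}{|Z|}\min\Big(1,D^2\frac{|B|}{|Z|}\Big)=O(Dh).
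\]
\end{lemma}

\begin{proof}
Choose $k=\binom{D+2}2$ independent uniform points $x_i\in Z$. The
\emph{closure} of a set is the intersection of the curves of degree $D$ through
it. Let $Z'$ consist of the points that lie in the closure of
$\{x_3,\dots,x_k\}$ with probability at most $1/10$. Markov's inequality gives
the bound on $|Z\setminus Z'|$.

Call $x_i$ \emph{free} if a curve of degree $D+1$ misses it and contains all
the others. The matrix of monomials of degree $D+1$ at the free points has
independent rows, so it has a nonzero maximal minor. At each place, scale the
points to unit vectors and subtract from each row that of the nearest earlier
free point. Let $\lambda_{v,i}$ be the value of $\lambda_v$ for that pair. The
product formula, with Hadamard's inequality at infinite places, gives
\[
\sum_i\sum_vw_v\lambda_{v,i}=O(kDh).
\]
So if $B$ contains $k_B$ free points, $\sum_Bw_B(k_B-1)_+=O(kDh)$.

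Put $\beta=|B|/|Z|$, and condition on $x_i,x_j$ being two given distinct points
of $B$. With probability at least $0.8$ both are outside the closure of the
rest. Both are then free, since we can add a line through one that misses the
other. With probability at least $1/2$, at most $2k\beta$ of the rest lie in
$B$. Writing $(k_B-1)_+$ as a sum of terms $1/k_B$ over ordered pairs of free
points in $B$, we get $\E(k_B-1)_+\ge ck^2\beta^2/(1+k\beta)$, and the lemma
follows.
\end{proof}

\begin{lemma}\label{size}
Take an $(s,t)$-subsystem, a number $2\le\rho\lesssim s$, and a family of
clusters. In each cluster $B$ mark $e(B)$ adjacent pairs, so that each flag is
in at most $2\rho$ of them and the line of each has at least $\rho$ flags in
$B$. Suppose that
\[
\sum_Bw_Be(B)\gtrsim hs^3t^2.
\]
Then, after shrinking clusters, there is a subfamily of total weight
$\approx h(s/\rho)^3$ in which $|B|\approx\rho^2t$ and
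$e(B)\approx\rho^3t^2$.
\end{lemma}

\begin{proof}
Each pair lies in clusters of total weight $\lesssim h$. We may therefore
discard a small enough proportion of the points or of the adjacent pairs. By
B\'ezout's theorem applied to the lines of $L$, a curve of degree $D$ contains
$\lesssim DN/s$ points. Take $K=t^{o(1)}$ large, and discard the exceptional
points of Lemma~\ref{det} for $Z=P$ and all dyadic $D\le s/K$. Then pass to
clusters with $m\le|B|<2m$.

We first show that $m\gtrsim t$. Otherwise $m\le t^{1-2\beta}$ for a fixed
$\beta>0$, which we take small. In case (K$'$), discard the pairs within a
column, which form a proportion $\lesssim1/s$. At most $st^\beta$ columns have
more than $N/(st^\beta)$ points. For a point $p$ outside such a column, the
clusters that contain $p$ and meet the column have weight $\lesssim h$. So pairs
with an end in these columns contribute
$\lesssim Nst^\beta hm\lesssim hs^3t^{2-\beta}$. Let $Z$ be the union of the
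other columns; it must have $\approx N$ points. In case (G$'$) let $Z=P$.

In either case Lemma~\ref{det} applies to $Z$ with
$D=\lceil st^{\beta/2}\rceil$ and $\alpha\lesssim t^{-\beta/2}$. As
$D^2m/|Z|=o(1)$, it gives $\sum w_B|B\cap Z'|^2\lesssim hN^2/D$, summed over the
clusters with at least two points in $Z'$. This contradicts
$\sum w_Be(B)\gtrsim hN^2/s$.

Since $m\gtrsim t$, we can use Lemma~\ref{det} for $P$ with
$D\approx\sqrt{N/m}$. The total weight is thus $\lesssim h(N/m)^{3/2}$, and the
weighted mean of $e(B)$ is $\gtrsim t^{1/2}m^{3/2}$. On the other hand
$e(B)\lesssim mt\rho$ by the degree bounds, and $e(B)\lesssim m^2/\rho$ by
\eqref{st}. These force $m\approx\rho^2t$. Discard the clusters in which $e(B)$
is less than half the mean.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{cells}]
Group the terms of Lemma~\ref{deep} by the place $v$ and by the power $\tau$ of
$10$ with $\tau\le\lambda_v(p,q)<10\tau$. Put $\delta_j=\exp(-\tau/10^j)$, and
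let $N_j(p)$ count the points within $\delta_j$ of $p$. For some
$1\le j\le\sqrt{\log t}$ we have $N_{j+1}(p)\le KN_{j-1}(p)$, where
$K=\exp(C\sqrt{\log t})$. Fix one $j$ that serves a proportion $\gtrsim1$ of the
sum.

For each $(v,\tau)$, take a maximal family of disjoint $\delta_{j-1}$-balls
centred at such points $p$. Every pair that we kept lies in the triple of one of
these balls. Each centre is within $\delta_{j+1}/2$ of at most $K^2$ centres,
because each of their balls has at least $N_{j+1}(p)/K^2$ points. Colour the
centres so that such neighbours differ, and keep the tripled balls of the best
colour. At finite places the factors $3$ and $1/2$ are omitted. These balls are
clusters at the site $(v,\delta_j)$.

The weighted number of adjacent pairs in these clusters is $\gtrsim hS^3t^2$.
Also $\log(1/\delta_j)\gtrsim t^\gamma a_v$. This gives the condition on sites
at infinite places, and by Markov's inequality each cluster contains a
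proportion $\lesssim t^{-\gamma}$ of all adjacent pairs.

Choose a dyadic $\rho\ge2$ so that a proportion $\gtrsim1$ of the weighted pairs
lie on lines with between $\rho$ and $2\rho$ flags in the cluster, and mark
these pairs. By Lemma~\ref{size} some cluster has $\approx\rho^3t^2$ pairs.
Hence $s=S/\rho\gtrsim t^{\gamma/3}$.

Apply Lemma~\ref{cut} with this $\rho$. In each cluster, on each marked line,
form as many disjoint pairs of flags as possible, each pair within one part.
Apart from flags whose line contains their part, at most a third stay unpaired.
The marked flags have total weight $\gtrsim hsS^2t^2$. A single flag is marked
in clusters of total weight $\lesssim hS/\rho=hs$, so the flags lost in
Lemma~\ref{cut} matter little. One of the $\lesssim\rho^2$ resulting
$(s,t)$-systems therefore has new pairs of total weight $\gtrsim hs^3t^2$. Apply
Lemma~\ref{size} to it with $2$ in place of $\rho$, and delete points of small
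degree in each cluster. We get clusters of total weight $\approx hs^3$, each
with $\approx t$ points and minimum degree $\gtrsim t$. The clusters through any
point have weight $\lesssim hs$.

Keep each site independently with probability equal to its weight divided by
$K'h$, where $K'=t^{o(1)}$ makes these numbers at most $1$. The surviving
clusters are the cells. A site has $\lesssim s^2$ clusters, so by Chebyshev's
inequality there are $\approx s^3$ cells with probability $1-o(1)$. Chernoff's
bound, applied to the $t^{O(1)}$ sets of sites of weight $\lesssim h$ listed at
the start of this subsection, gives the assertion about close pairs. In case
(K$'$) it also gives (K).

In case (G$'$), let $Z$ be any set of at least $t^{0.9}$ points, and apply
Lemma~\ref{det} with $D=\lceil s/\sqrt r\rceil$ and $\alpha=t^{-0.2}$. The
exceptional points contribute $\lesssim\alpha hs$, so
\[
\sum_{B:\ |B\cap Z|\ge r|Z|/s^2}w_B\frac{|B\cap Z|}{|Z|}
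\lesssim\frac{hs}{\sqrt r}.
\]
For $j=2$ use this with $Z=B_1$. For $j=3$ use it with $\sqrt r$ in place of
$r$, both for $Z=B_1$ and for $Z=B_1\cap B_2$; the latter set has more than
$t/s^4$ points in any tuple counted by (G). This bounds the expected number of
tuples in (G) with distinct sites. Tuples with a repeated site repeat a cell,
and there are $\lesssim Ns^{j-1}$ of them. Markov's inequality, for all dyadic
$r$ at once, gives (G).
\end{proof}

Both alternatives of Lemma~\ref{cells} were shown to be impossible, so
Theorem~\ref{main} is proved.

\end{document}
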